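# Site percolation on planar graphs. I. Crossings and vertex extremal length. II. Circle packings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider site percolation on planar graphs with no symmetry and no bound on the degrees. For every $p>\frac12$ we bound from below the probability of crossing a triangulated quadrilateral, in terms of $p$ and the vertex extremal length alone. In particular, Benjamini's crossing bound for square tilings holds for every $p>\frac12$. We then prove that for every $p<\frac12$ no circle packing has an open path to infinity, and that connections decay exponentially when the radii are bounded. The threshold $\frac12$ is optimal. The point $p=\frac12$ itself is not settled.

## 1. Introduction

We show that $\frac12$ is a universal threshold for site percolation on packings of round shapes. First we estimate crossing probabilities in an arbitrary planar graph, and obtain the bound for square tilings as a special case. Then we apply the estimate to circle packings and to infinite triangulations.

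The questions come from I. Benjamini [2]. Tile a square by smaller squares, no four of which meet at a point, and colour each tile black with probability $p$. He conjectured that for $p=\frac12$ a black crossing has probability at least a universal constant, and pointed out that this was open even for $p=\frac23$. R. Peled [13] proved such a bound for $p$ very close to $1$. He also proved that for very small $p$ no circle packing has an open path to infinity, with exponential decay for bounded radii, and conjectured that the correct constant is $\frac12$. A. Glazman, M. Harel and N. Zelesko [6] obtained $p_c\ge\frac12$ for invariantly amenable unimodular random planar graphs. Their result does not apply to an individual packing and gives no crossing bound.

Our starting point is the colour switching in S. Smirnov's proof of Cardy's formula [14]. After one arm has been explored, the unexplored colours can be reversed at no cost, and Smirnov remarks that the resulting identity holds on any triangulation. M. Khristoforov and Smirnov [10] recast it in terms of loops, and OpenAI [12] derived from it an orthogonality relation for the triangles. That relation quickly bounds crossings by a Dirichlet energy, which is a sum over edges (Lemma 2.1). We regard this step as a direct consequence of [12].

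Such a bound does not suffice for packings. A tile with many tiny neighbours contributes its area multiplied by its degree, so the energy can be arbitrarily large.

The main new step removes the large degrees. We replace a site by a star with boundedly many leaves, and repeat. The construction resembles the star-tree transform of O. Gurel-Gurevich and A. Nachmias [8]. The loss of connectivity is paid for by raising the parameter of the centre to $\frac12$, in the spirit of M. Aizenman and G. Grimmett [1]. The payment is sufficient if the arms of a pivotal site touch many leaves of the star.

On a lattice this last property would follow from Russo–Seymour–Welsh estimates, which are unavailable here. We deduce it instead from a second colour switching, together with a two-copy argument adapted from N. Gladkov [5]. Colour switching needs a fair environment, and Euler's formula always provides a site whose environment is close enough to fair.

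Every replacement uses some of the room between $p$ and $\frac12$, and our constants blow up as $p\to\frac12$. Thus the conjectures of [2] and [13] at exactly $p=\frac12$ are not proved here.

### Setup and notation

Sites are coloured blue or yellow independently. A site is *fair* if each colour has probability $\frac12$. We write $N(X)$ for the set of sites outside $X$ with a neighbour in $X$. A *certificate* for an event in a configuration is a set of sites whose colours force the event. Harris' inequality and Russo's formula are used freely, see [7].

A *quadrilateral* is a finite simple plane graph whose outer face is bounded by a cycle $a_1a_2a_3a_4$. These four sites are its *corners*, and the others are *inner* sites. It is *triangulated* if all inner faces are triangles. The corners $a_1,a_3$ are always blue and $a_2,a_4$ are always yellow. We denote by $E$ the event that a blue path joins $a_1$ to $a_3$.

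The *vertex extremal length* between $a_2$ and $a_4$ is
$$L=\min\sum_{v\ \mathrm{inner}}\mathbb P(v\in\gamma)^2 .$$
The minimum is over all laws of a random simple path $\gamma$ from $a_2$ to $a_4$ through inner sites, and $L=\infty$ if there is no such path. By the minimax theorem this agrees with the usual definition through vertex metrics.

## 2. Crossing probabilities

**Theorem 1.** *For every $p<\frac12$ there is $C(p)<\infty$ with the following property. If the inner sites of a quadrilateral are blue with probability $p$, then*
$$\mathbb P(E)\le 1-e^{-C(p)(1+L)} .$$

In a triangulated quadrilateral, $E$ fails exactly when a yellow path joins $a_2$ to $a_4$ (Lemma 4.1). Hence:

**Corollary 1.** *If the inner sites of a triangulated quadrilateral are yellow with probability $p>\frac12$, then a yellow path joins $a_2$ to $a_4$ with probability at least $e^{-C(1-p)\cdot(1+L)}$.*

Now take a finite tiling of the unit square by squares, no four meeting at a point. The tiles and the four sides form a triangulated quadrilateral. A uniformly random horizontal line meets a tile of side $s$ with probability $s$, so $L\le\sum s^2=1$.

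**Corollary 2 (Square tilings).** *For every $p>\frac12$ there is $c(p)>0$ such that, in every such tiling with tiles black with probability $p$, a black left-right crossing has probability at least $c(p)$.*

**Remark 1.** Theorem 1 fails for $p>\frac12$, since the triangular lattice is then supercritical [9]. The linear dependence on $L$ is also optimal. If the inner sites form a path of $n$ sites from $a_2$ to $a_4$, each adjacent to $a_1$ and $a_3$, then $L=n$ and $\mathbb P(E)=1-(1-p)^n$.

In the rest of this section, quadrilaterals contain neither of the edges $a_1a_3$ and $a_2a_4$. Theorem 1 is trivial otherwise.

### 2.1. Proof of an energy bound for fair colourings

**Lemma 2.1.** *Let $G$ be a triangulated quadrilateral whose inner sites are fair. Let $h$ be a real function on the sites other than $a_2,a_4$, with $h(a_1)=0$ and $h(a_3)=1$. Let $\mathcal E$ be the sum of $(h(x)-h(y))^2$ over the edges $xy$ between such sites. Then $\mathbb P(E)\le 1-64^{-3\mathcal E-5}$.*

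*Proof.* Call a *crossing* a monochrome path of inner sites from a neighbour of $a_1$ to a neighbour of $a_3$. Let $n$ be the number of yellow clusters of inner sites that contain a crossing. We estimate $\mathbb En$ from both sides.

*Upper bound.* Form a graph $\Gamma$ with a vertex in every triangle of $G$ and an edge across every inner edge. Add an edge passing outside $a_2$ and joining the triangles on $a_1a_2$ and $a_2a_3$, and a similar edge outside $a_4$. Then $\Gamma$ is connected and trivalent. Its bounded faces are the inner sites together with $a_2$ and $a_4$, while $a_1$ and $a_3$ share the unbounded face. Recolour $a_2,a_4$ by fair coins. The edges of $\Gamma$ separating different colours form a uniform even subgraph, so we may use the vectors $H_e$ and $Z_t$ of Lemma 4.2.

Let $t$ be a triangle containing neither $a_2$ nor $a_4$. Let $\theta_j(t)$ be the counterclockwise increment of $h$ along its side $e_j(t)$, $j=0,1,2$. The increments sum to zero. So, with $\tau=e^{2\pi i/3}$, we can write $\theta_j(t)=c_t\tau^j+\bar c_t\tau^{-j}$, and $\sum_j\theta_j(t)^2=6|c_t|^2$. Summing over these triangles, put
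$$X=\sum_{t,j}\theta_j(t)H_{e_j(t)}=2\operatorname{Re}\sum_t c_tZ_t .$$
Lemma 4.2 gives $\|X\|^2\le4\sum_t|c_t|^2\le\frac43\mathcal E$.

The neighbours of $a_2$ form a path $P_2$ from $a_1$ to $a_3$, and those of $a_4$ form a path $P_4$. An edge shared by two of our triangles cancels in $X$, so
$$X=\pm\Big(\sum_{e\in P_2}dh(e)H_e-\sum_{e\in P_4}dh(e)H_e\Big),$$
where the increments $dh$ sum to $1$ along each path.

Take a cluster counted by $n$ which is adjacent to neither $a_2$ nor $a_4$. Its outer boundary is an occupied circuit $\ell$ of $\Gamma$. The edges dual to $P_2$ lie in one component $C$ of $\Gamma\setminus\ell$, since they are joined through the triangles at $a_2$.

The edges dual to $P_4$ are not in $C$. Indeed, a path in $\Gamma$ from the first family to the second must cross the yellow path from $a_1$ to $a_3$, and it can do so only on or inside $\ell$. Hence $|X(\ell,C)|=1$.

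Distinct clusters give distinct circuits. By planarity, at most one cluster counted by $n$ is adjacent to $a_2$, and at most one to $a_4$. Therefore $\mathbb En\le\frac43\mathcal E+2$.

*Lower bound.* Let $x_1,\dots,x_r$ be the inner neighbours of $a_1$, in order. Let $u_i$ be the probability that no blue crossing starts in $\{x_1,\dots,x_i\}$. Then $u_0=1$ and $u_r=1-\mathbb P(E)$, and Harris' inequality gives $u_{i+1}\ge u_i/2$.

Suppose that $u_r\le64^{-m}$. We can then find consecutive blocks $X_1,\dots,X_{2m}$ of the sites $x_i$, across each of which $u$ is multiplied by a factor in $[\frac18,\frac14]$. By Harris' inequality, a blue crossing starts in a given block with probability at least $\frac34$. By symmetry the same holds for yellow.

So with probability at least $\frac12$, a yellow crossing starts in $X_{2j-1}$ and a blue one starts in $X_{2j}$. For different $j$ these yellow crossings are separated by blue ones, so $\mathbb En\ge m/2$. Thus $m\le3\mathcal E+4$, and the Lemma follows. ∎

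### 2.2. Proof that the arms of a pivotal site spread

In this subsection $G$ is a triangulated quadrilateral. Every inner site is either fair or *biased*, which means blue with a fixed probability $p\in[\frac14,\frac12)$. We assume that some site is biased. The biased sites and the corners are called *marked*. A *fair cluster* is a monochrome component of the set of fair sites.

For a marked site $v$, let $d(v)$ be the largest number of distinct marked sites $x\ne v$ that can be linked to $v$ as follows. Each link is an edge $vx$ or a fair blue cluster adjacent to both $v$ and $x$, and no cluster is used twice.

**Lemma 2.2.** *Some biased site $v$ has $\mathbb E\,d(v)\le60$.*

*Proof.* Let $n$ be the number of marked sites, and fix the colouring. Consider the bipartite adjacency graph between the marked sites and the fair blue clusters with at least three marked neighbours. It is planar. If it has $k$ clusters and $e$ edges, then $3k\le e\le2(n+k)$, so $e\le6n$.

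Next join two marked sites if they are adjacent, or are the only two marked neighbours of a fair blue cluster. This simple planar graph has degree sum at most $6n$.

The number $d(v)$ is at most the sum of the degrees of $v$ in the two graphs, so $\sum_vd(v)\le12n$. At least $n/5$ of the marked sites are biased. ∎

Fix such a site $v$. Its neighbours form a cycle $R$, the *ring*. Paths, clusters and neighbourhoods are now taken in $G-v$. Let $C_i$ be the monochrome cluster of $a_i$. We say that a colour *touches* a set if one of the two clusters $C_i$ of that colour meets it. Otherwise the colour *misses* the set.

Let $\Pi$ be the event that $v$ is pivotal for $E$. It says that $C_1\ne C_3$ and both meet $R$. By Lemma 4.1, it equivalently says that $C_2\ne C_4$ and both meet $R$.

On $\Pi$, planarity places the sets $C_i\cap R$ in four disjoint arcs of $R$, in the same cyclic order as the corners. The shortest such arcs are the *spans* of the clusters, and their endpoints are the *ends*. There are at most eight ends.

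For an arc $T\ne R$ and a colour $c$, let $K$ be the union of the clusters of colour $c$ that meet $T$. Define the *zone*
$$Z(T,c)=T\cup K\cup N(K).$$
A zone can be found by an exploration that queries only its own sites. Conditioning on a zone always includes conditioning on its colours. The zone determines whether $c$ misses $T$. If it does, both clusters $C_i$ of colour $c$ avoid the zone.

Let $J\ne R$ be an arc. For a subarc $I$, write $J^-$ and $J^+$ for the parts of $J$ before and after $I$. Let $U_J(I)$ be the event that, for some colours $c^-$ and $c^+$, there is a path from a corner to $I$ avoiding $Z(J^-,c^-)\cup Z(J^+,c^+)$. The colours along this path are arbitrary. The event increases with $I$.

**Lemma 2.3 (Colour switching).** *For any family of disjoint subarcs $I$ of $J$, we have $\sum_I\mathbb P(U_J(I))\le2000$.*

*Proof.* Fix the corner $a$ and the two colours; there are $16$ choices. Let $K^-(I)$ be the union of the fair clusters of colour $c^-$ meeting $J^-$, and put
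$$Y(I)=J^-\cup K^-(I)\cup N(K^-(I)).$$
Let $K^+(I)$ be the set of sites joined to $J^+$ by paths of fair sites of colour $c^+$ lying outside $Y(I)$. Our event implies the event $U'(I)$ that some path from $a$ to $I$ avoids $Y(I)\cup J^+\cup K^+(I)$.

The set $Y(I)$ is found without looking outside it. We may therefore reverse the colours of the fair sites outside $Y(I)$, and so $\mathbb P(U'(I))$ does not depend on $c^+$. Reversing all fair colours shows that it does not depend on $c^-$ either. We take $c^-$ blue and $c^+$ yellow.

It remains to show that $U'(I)$ then holds for at most $2(1+d(v))$ of the arcs, since $16\cdot2\cdot61<2000$. Discard every second arc for which it holds. Let $I_1,\dots,I_r$ be the remaining ones, in order; no two are adjacent. Write $Y_i=Y(I_i)$, so that $Y_1\subset\dots\subset Y_r$. Let $P_i$ be the path for $I_i$, stopped at its first site $e_i$ in $I_i$. It meets $J$ only at $e_i$.

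Fix $i<r$. Follow $P_i$ backwards from $e_i$ to the first site $o$ of $P_{i+1}$, and then follow $P_{i+1}$ to $e_{i+1}$. This path $Q$ and the subarc $[e_i,e_{i+1}]$ of $J$ form a cycle. Let $\Delta$ be its closed side not containing $v$. If $\Delta$ contains the outer face, triangulate that face by an edge between corners.

The set $Y_i$ avoids $Q$, and each of its components meets the part of $J$ before $I_i$. The cycle formed by $Q$ and $v$ separates that part of $J$ from $\Delta\setminus Q$. Hence $Y_i\cap\Delta=\emptyset$.

Choose $z\in J$ strictly between $I_i$ and $I_{i+1}$. Apply Lemma 4.1 in $\Delta$, with the four boundary sites $e_i,z,e_{i+1},o$. A path of fair yellow sites from $[z,e_{i+1}]$ to the side $oe_i$ would lie in $K^+(I_i)$ and meet $P_i$, which is impossible. So some path of marked sites and fair blue sites joins $[e_i,z]$ to the side $e_{i+1}o$.

Up to and including its first marked site, this path stays in $Y_{i+1}$, which $P_{i+1}$ avoids. So it does contain a marked site, and the first one, $x_i$, lies in $Y_{i+1}\setminus Y_i$. Either $x_i$ is adjacent to $v$, or the path starts in a fair blue cluster adjacent to both $v$ and $x_i$. That cluster is contained in $K^-(I_{i+1})$, and is not contained in $K^-(I_i)$ because it meets $\Delta$.

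Thus the sites $x_i$ are distinct, and so are the clusters. Hence $r-1\le d(v)$. ∎

The event $\Pi$ may be very unlikely, so Lemma 2.3 cannot be applied directly under the conditioned law. The next lemma makes the transfer.

**Lemma 2.4 (Two copies).** *Let $Z=Z(T,c)$, let $A$ be an event determined by $Z$, and let $F$ be any event. Let $B$ be the event that $\Pi$ occurs, $c$ misses $T$, and $F$ has a certificate disjoint from $Z$. Then*
$$\mathbb P(B\cap A)\le4\,\mathbb P(A)^{1/2}\,\mathbb P(\Pi\cap F).$$
*The same holds after conditioning on the colours of any fixed set of sites.*

*Proof.* Assume that $c$ is blue; the other case is identical. Let $\omega',\omega''$ share the zone $Z$ and be conditionally independent outside it. By the Cauchy–Schwarz inequality,
$$\mathbb P(B\cap A)^2\le\mathbb P(A)\,\mathbb P(\omega',\omega''\in B).$$
Suppose that $\omega',\omega''\in B$. We will find certificates for $\Pi\cap F$ in the two configurations which use only yellow sites of $Z$ and share at most two of them. Lemma 4.3 then bounds the last probability by $16\,\mathbb P(\Pi\cap F)^2$, as required.

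In either configuration, $\Pi$ is certified by blue paths from $a_1$ and $a_3$ to $R$, together with one of the yellow sets $N(C_1)$, $N(C_3)$. The blue paths and the certificate for $F$ avoid $Z$. So only the sets $W_i=N(C_i)\cap Z$, $i=1,3$, matter. They lie in $Z\setminus K$.

Contract $K\cup\{v\}$ to a vertex $x$, along a spanning tree whose edges at $v$ go to $T$, and delete loops. The edges from $v$ to $R\setminus T$ remain consecutive around $x$. Every site of $Z\setminus K$ has an edge to $x$ outside this group. Choose one such edge for each site. This gives a linear order on $Z\setminus K$, the same for both configurations.

There are no $z_1<z_2<z_3$ with $z_1,z_3\in W_1$ and $z_2\in W_3$. Otherwise $x$, $z_1$, a path in $C_1$, and $z_3$ would form a cycle. The connected set $C_3\cup\{z_2\}$ avoids this cycle, yet it is attached to $x$ on both sides: by the chosen edge of $z_2$, and by an edge from $v$ to $R\setminus T$. The same holds with $W_1$ and $W_3$ exchanged.

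If, in one of the configurations, $W_1$ or $W_3$ has at most two elements, we use that set and are done. Otherwise, in each configuration, one of the two sets lies weakly below some threshold and the other lies weakly above it. Use the lower set in the configuration with the smaller threshold, and the upper set in the other. These share at most one site. ∎

For a nonempty set $\Sigma\subset R$, the *gaps* of $\Sigma$ are the maximal arcs of $R\setminus\Sigma$.

**Lemma 2.5 (Spreading).** *For every $k$ and $\delta>0$ there is $D_0=D_0(k,\delta)$ with the following property. Every nonempty $\Sigma_0\subset R$ with at most $10$ sites is contained in a set $\Sigma\subset R$ with at most $D_0$ sites such that, with probability at least $(1-\delta)\mathbb P(\Pi)$, the event $\Pi$ occurs and each of $C_1,C_3$ meets $\Sigma$ or at least $k$ gaps of $\Sigma$.*

*Proof.* Call a subarc $I$ of an arc $J\neq R$ *isolated* if $\Pi$ occurs and one of the following holds.

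1. Some colour $c$ misses $R\setminus I$.
2. There are colours $c^\pm$ such that $c^\pm$ misses $J^\pm$, the zones $Z^\pm=Z(J^\pm,c^\pm)$ are disjoint, and for each sign some $C_i$ of colour $c^\pm$ meets $I$ and avoids both zones.

*Step 1: isolated arcs are rare.* Consider disjoint subarcs $I$ of $J$, each with $\mathbb P(U_J(I))\le\eta\le1$. We claim that
$$\sum_I\mathbb P(I\text{ is isolated})\le48\,\eta^{1/4}\,\mathbb P(\Pi).\tag{1}$$

For case 1, apply Lemma 2.4 to $Z(R\setminus I,c)$. Let $A$ be the event that a path from a corner to $I$ avoids this zone; then $A\subset U_J(I)$. Let $F$ be the event that both clusters $C_i$ of colour $c$ meet $I$. On $\Pi\cap F$ the arc $I$ contains a span of the other colour, so this happens for at most two of the arcs. Summing over $I$ and $c$ gives at most $16\eta^{1/2}\mathbb P(\Pi)$.

For case 2, fix $c^\pm$. Let $A\subset U_J(I)$ be the event that $Z^-$ and $Z^+$ are disjoint and some path from a corner to $I$ avoids both. Put $q=\mathbb P(A\mid Z^-)$, and split $A$ into
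$$A_1=A\cap\{q\le\sqrt\eta\},\qquad A_2=A\cap\{q>\sqrt\eta\}.$$
Clearly $\mathbb P(A_1\mid Z^-)\le\sqrt\eta$. Each possible value of a coloured zone is a cylinder event, and two such events with disjoint supports are independent. Hence
$$\mathbb P(A_2\mid Z^+)\le\mathbb P(q>\sqrt\eta)\le\sqrt\eta .$$

Condition on a value of $Z^-$ for which $c^-$ misses $J^-$. Apply Lemma 2.4 to the zone $Z^+$, the event $A_1$, and $F=\{c^-\text{ touches }I\}$. After averaging, the part of case 2 contained in $A_1$ has probability at most
$$4\eta^{1/4}\,\mathbb P(\Pi,\ c^-\text{ touches }I\text{ and misses }J^-).$$
These last events are disjoint for different $I$. Conditioning on $Z^+$ treats $A_2$ in the same way. There are four pairs of colours, so case 2 contributes at most $32\eta^{1/4}\mathbb P(\Pi)$. This proves (1).

*Step 2: a sufficient condition for isolation.* Suppose that $\Pi$ occurs, that a cluster $C\in\{C_1,C_3\}$ meets $I$ but not $J\setminus I$, and that $J\setminus I$ contains no end. We claim that $I$ is isolated.

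We use the following curves. Let $x,y\in R$ lie in clusters $C_i,C_j$ of the same colour. There is a simple closed curve through $v$, $x$ and $y$ that otherwise runs in $C_i\cup C_j$, and crosses the outer face if $i\ne j$. Call it the curve through $x$ and $y$.

Suppose first that some colour $c$ touches $I$ and misses $J\setminus I$. If it also misses $R\setminus J$, we are in case 1. If not, take the curve through a touched site of $I$ and a touched site of $R\setminus J$. It separates $J^-$ from $J^+$ and avoids both of their zones of colour $c$. So these zones are disjoint, and case 2 holds with $c^-=c^+=c$.

Suppose now that there is no such colour. Then the other blue cluster $C'$ meets $J\setminus I$, say in $J^+$. Since $J^+$ contains no end, it lies in the span of $C'$. That span has an end in $I$, because $C$ meets $I$.

So both blue clusters meet $I$, and between them $I$ contains the span of a yellow cluster $Y$. Yellow must therefore touch $J\setminus I$. It can do so only in $J^-$, through the other yellow cluster $Y'$, and then $J^-$ lies in the span of $Y'$. Take $c^-$ blue and $c^+$ yellow, so that $c^\pm$ misses $J^\pm$.

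Consider the curve through the two yellow ends next to the span of $C'$. The zone $Z^+$ avoids this curve, so it lies strictly on the side of $C'$. The cluster $C$ and the blue clusters meeting $J^-$ lie strictly on the other side. Hence $Z^+$ is disjoint from both $C$ and $Z^-$.

In the same way, the curve through the two blue ends next to the span of $Y'$ shows that $Y$ avoids $Z^-$. Finally, $C$ avoids $Z^-$ and $Y$ avoids $Z^+$ because $c^\pm$ misses $J^\pm$. Thus case 2 holds.

*Step 3: choice of $\Sigma$.* Put $m=k+8$. We construct sets $\Sigma_0\subset\dots\subset\Sigma_m=\Sigma$. Given $\Sigma_j$, define $\eta_j$ by $48\eta_j^{1/4}|\Sigma_j|=\delta/m$; we may assume $\delta<1$.

In each gap $J$ of $\Sigma_j$, take the longest initial arc $I$, possibly empty, with $\mathbb P(U_J(I))\le\eta_j$. Put the next site, if there is one, into $\Sigma_{j+1}$, and continue after it. Each such arc together with the next site has $\mathbb P(U_J)>\eta_j$. By Lemma 2.3, at most $2000/\eta_j$ sites are added in $J$. Therefore $|\Sigma|$ is bounded in terms of $k$ and $\delta$.

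By (1), outside an event of probability at most $\delta\,\mathbb P(\Pi)$, no gap of any $\Sigma_{j+1}$ is isolated in the gap of $\Sigma_j$ containing it.

Suppose that $\Pi$ occurs and that $C\in\{C_1,C_3\}$ avoids $\Sigma$ and meets fewer than $k$ of its gaps. Pick $x\in C\cap R$, and let $J_j$ be the gap of $\Sigma_j$ containing $x$. Among the $m$ disjoint sets $J_j\setminus J_{j+1}$, fewer than $k$ meet $C$ and at most eight contain an end. So one of them does neither. By Step 2, the corresponding $J_{j+1}$ is isolated in $J_j$. ∎

The conclusion of Lemma 2.5 remains true when $\Sigma$ is enlarged.

### 2.3. Proof of Theorem 1

By monotonicity we may assume $p\ge\frac14$. Adding inner sites and edges does not decrease $\mathbb P(E)$ and does not increase $L$. So we may assume that every face of the given quadrilateral $M$ is bounded by a cycle.

Let $\gamma$ be a random path attaining $L$. The *height* $y_f$ of an inner face $f$ is the probability that $f$ lies on the same side of $\gamma$ as $a_3$. Faces at $a_1$ have height $0$, and faces at $a_3$ have height $1$. The *weight* of an edge between inner faces $f,f'$ is $|y_f-y_{f'}|$. For an inner vertex $v$, let $s(v)$ be the total weight of its edges. Then $s(v)\le2\,\mathbb P(v\in\gamma)$, so
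$$\sum_vs(v)^2\le4L.\tag{2}$$

Place a fair *face site* in every inner face of $M$, and join it to all vertices of that face. This gives a triangulated quadrilateral $G(M)$, in which $E$ is at least as likely as in $M$. Initially all inner vertices of $M$ are biased. We now modify $M$ until none is.

Put $\varepsilon=\frac12-p$. Choose $k$ with $(3/4)^k\le\varepsilon/2$, and let $D=3D_0(k,\varepsilon)$.

*One replacement.* Choose a biased vertex $v$ by Lemma 2.2. Its ring alternates between face sites and vertices of $M$. Give each of the latter the weight of its edge to $v$.

Choose a set $\Sigma_0$ of at most $10$ of these vertices, and at least two, so that every gap has weight at most $s(v)/8$. To do so, start from any two, go around the ring, and add a vertex whenever the weight of the current gap would exceed $s(v)/8$.

Apply Lemma 2.5 with $\delta=\varepsilon$. Then add to $\Sigma$ the two face sites next to each of its vertices. Now $|\Sigma|\le D$, and every gap is bounded by face sites.

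For each gap $I$, create a new biased vertex $w_I$. Transfer to it the edges from $v$ to the vertices in $I$, and join it to $v$. Declare $v$ fair. The new graph $M'$ is simple, and its faces are again bounded by cycles. They correspond to the faces of $M$ and keep their heights.

In $G(M')$, the site $v$ is adjacent to $\Sigma$ and to all the $w_I$, and $w_I$ is adjacent to every site of $I$. Deleting $v$ and the $w_I$ leaves $G(M)-v$.

This replacement does not decrease $\mathbb P(E)$. A blue connection in $G(M)-v$ is unaffected. Every other way for $E$ to occur in $G(M)$ requires $\Pi$, and contributes $p\,\mathbb P(\Pi)$ in total.

On the event of Lemma 2.5, each of $C_1,C_3$ is joined to $v$, directly or through a blue $w_I$, except with probability at most $(3/4)^k$. So in $G(M')$ the event $\Pi$ contributes at least
$$(1-\varepsilon)\cdot\tfrac12\big(1-2(3/4)^k\big)\,\mathbb P(\Pi)\ge\tfrac12(1-\varepsilon)^2\,\mathbb P(\Pi)\ge p\,\mathbb P(\Pi).$$

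*Iteration.* In $M'$, the vertex $v$ has degree at most $D$, and $s(v)$ has not increased. The other old vertices keep their degrees and their values of $s$.

Each $w_I$ has smaller degree than $v$ had, because $v$ kept at least two of its edges. So the procedure stops after finitely many replacements, in whatever order Lemma 2.2 selects them.

The weight of the edge $vw_I$ is at most the weight of $I$. Hence $s(w_I)$ is at most twice the weight of $I$. With $s(v)$ denoting the value before the replacement,
$$\sum_Is(w_I)^2\le\frac{s(v)}4\cdot2s(v)=\frac{s(v)^2}2 .$$
Sum this over the generations and use (2). In the final graph $M^*$, all inner vertices are fair and have degree at most $D$, and $\sum_vs(v)^2\le8L$.

*Conclusion.* Define $h$ on $G(M^*)$ as follows. At a face site it is the height of the face. At a vertex other than $a_2,a_4$ it is the height of any incident inner face. Then $h(a_1)=0$ and $h(a_3)=1$.

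Put $s(a_1)=s(a_3)=0$. An edge from a vertex $v$ to a face site contributes at most $s(v)^2$ to the energy. An edge $vw$ of $M^*$ contributes at most $2s(v)^2+2s(w)^2$. Thus $\mathcal E\le3D\sum_vs(v)^2\le24DL$. Lemma 2.1 now gives
$$\mathbb P(E)\le1-64^{-72DL-5},$$
which proves the Theorem. ∎

## 3. Circle packings

A *circle packing* is a collection of closed discs in the plane with disjoint interiors. Accumulation points are allowed. Each disc is blue with probability $p$. A *chain* is a sequence of blue discs in which consecutive discs are tangent.

**Theorem 2 (Packings).** *Let $p<\frac12$.*

1. *In every circle packing, almost surely there is no chain leaving all bounded sets.*
2. *There is $c(p)>0$ such that, if all diameters are at most $\rho$, then for every $r>0$ a chain joins a given disc to a disc at distance at least $r$ from it with probability at most $e^{-c(p)r/\rho}$.*

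This is Peled's theorem [13], with his small constant replaced by any $p<\frac12$. The hexagonal packing shows that both statements fail for $p>\frac12$.

By a theorem of Z.-X. He and O. Schramm [4], every simple, locally finite, one-ended planar triangulation is the tangency graph of a circle packing whose carrier is the plane or the unit disc. Exactly one of the two cases occurs, and the packing is locally finite in its carrier. The triangulation is called *parabolic* in the first case and *hyperbolic* in the second.

**Theorem 3 (Triangulations).** *For site percolation on such a triangulation, with no assumption on the degrees, $p_c\ge\frac12$ in the parabolic case and $p_c\le\frac12$ in the hyperbolic case.*

### 3.1. Proof for packings

Events defined by the existence of a finite chain are increasing limits of the same events for finite subpackings. So it suffices to prove each estimate uniformly over finite packings.

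Consider a rectangle of width $r$ and height $4r$, and the event that the blue discs cross it horizontally. After making it slightly narrower and taller, we may assume that it is in general position.

Form a quadrilateral whose corners are the four sides, with $a_1,a_3$ the vertical ones. Its inner sites are the discs meeting the rectangle. Join tangent discs when the point of tangency is in the rectangle, and join discs to the sides they meet.

A generic vertical segment from bottom to top meets a sequence of discs, and only finitely many sequences occur. Choose one segment for each sequence, and join the consecutive objects along it. The graph remains planar, and a horizontal crossing implies $E$.

A uniformly random vertical segment now defines a path from $a_2$ to $a_4$. Before the perturbation, it meets a disc $S$ with probability at most $\min(\operatorname{diam}S,r)/r$. Each disc meeting the rectangle contains a disc of diameter $\min(\operatorname{diam}S,r)$ lying within distance $r$ of the rectangle. Comparing areas gives $L\le25$ for a small enough perturbation.

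By Theorem 1, the crossing fails with probability bounded below in terms of $p$. Any crossing of the annulus $A_r=[-2r,2r]^2\setminus(-r,r)^2$ crosses one of four such rectangles in the short direction. Harris' inequality therefore gives $b(p)>0$ with
$$\mathbb P(\text{a finite chain crosses }A_r)\le1-b(p)\tag{3}$$
for every packing and every $r$.

Only finitely many discs of diameter greater than $r$ meet $A_r$. So we can choose $r_j\to\infty$ such that no disc meets two of the annuli $A_{r_j}$. Their crossing events are independent, and (3) proves the first statement.

For the second, scale so that $\rho=1$. Let $\theta_q(r)$ be the supremum, over finite packings and points $x$, of the probability at parameter $q$ that the blue discs connect the ball $B(x,1)$ to the circle of radius $r$ about $x$. Put $\theta_q(r)=1$ for $r<1$. Applying (3) to the annuli $A_{4^j}$ gives, for every $q<\frac12$,
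$$\theta_q(r)\le Cr^{-\alpha},\qquad \alpha=\alpha(q)\in(0,1).\tag{4}$$

We improve (4) by the method of H. Duminil-Copin, A. Raoufi and V. Tassion [3]. The event above can be decided by choosing a uniform integer $j\in[1,r]$ and exploring the blue clusters that meet the circle of radius $j$ about $x$. A disc with centre $z$ is queried with probability at most $\theta_q\big(\big||z-x|-j\big|\big)$. Averaged over $j$, this is at most $Cr^{-1}\sum_{0\le i\le r}\theta_q(i)$.

Let $q_1<q_2<\frac12$, and let $r$ be so large that $\theta_{q_2}(r)\le\frac12$. Integrating Lemma 4.4 from $q_1$ to $q_2$ gives
$$\theta_{q_1}(r)\le\exp\Big(-c\,(q_2-q_1)\,r\Big/\sum_{0\le i\le r}\theta_{q_2}(i)\Big).\tag{5}$$

Choose $p<p'<p''<\frac12$. By (4) at $p''$ and (5), the function $\theta_{p'}$ decays like a stretched exponential, so it is summable. A second application of (5) gives
$$\theta_p(r)\le Ce^{-cr}.\tag{6}$$
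The probability in the second statement is also at most $p<\frac12$, since the given disc must be blue. So the prefactor can be removed by decreasing $c$. ∎

### 3.2. Proof for triangulations

In the parabolic case, an infinite cluster contains a chain leaving all bounded sets. Theorem 2 excludes this for $p<\frac12$.

In the hyperbolic case we follow Peled's deduction in [13]. Let discs be yellow with probability $p>\frac12$, and suppose that almost surely all yellow clusters are finite.

Fix a small $\rho>0$. Take a finite connected set $K$ of discs whose union has diameter at least $1$ and which contains every disc of diameter greater than $\rho$. The union of $K$ with the yellow clusters meeting or adjacent to it is finite. In a one-ended triangulation, its outer boundary contains a blue cycle surrounding $K$.

Thus almost surely there is a chain of diameter at least $1$ made of discs of diameter at most $\rho$. Cover the unit disc by $C\rho^{-2}$ balls of radius $\rho$. By (6), such a chain exists with probability at most $C\rho^{-2}e^{-c/\rho}$. This is less than $1$ for small $\rho$, a contradiction. Hence $p_c\le\frac12$. ∎

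## 4. Appendix: Known estimates

Here we state the external tools used above. Two of them are needed in slightly greater generality than in the literature, and for these we include proofs.

**Lemma 4.1 (Hex lemma).** *Divide the boundary cycle of a triangulated disc by four of its sites into four closed arcs. For any partition of the sites into two classes, exactly one of the following occurs: a path of the first class joins the first and third arcs, or a path of the second class joins the second and fourth arcs.*

This is the self-duality of site percolation on triangulations, see [9].

For the next lemma, let $\Gamma$ be a finite connected trivalent plane graph without loops; multiple edges are allowed. Choose an even subgraph uniformly. It is a disjoint union of *occupied* circuits.

Consider the pairs $(\ell,C)$, where $\ell$ is an occupied circuit and $C$ is a component of the topological graph $\Gamma\setminus\ell$. For functions of such pairs, put $\langle F,F'\rangle=\mathbb E\sum_{(\ell,C)}F\overline{F'}$. Let $H_e(\ell,C)$ be the indicator that the interior of the edge $e$ lies in $C$. For a vertex $t$ with edges $e_0,e_1,e_2$ in counterclockwise order, put $Z_t=\sum_j\tau^jH_{e_j}$, where $\tau=e^{2\pi i/3}$.

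**Lemma 4.2 (Orthogonality).** *We have $\|Z_t\|\le1$, and $\langle Z_t,Z_u\rangle=0$ for $t\ne u$.*

The statement and its proof are from [12, Section 2], where $\Gamma$ is dual to a simple triangulation.

*Proof.* If $\ell$ avoids $t$, the three edges at $t$ lie in one component, and $Z_t(\ell,\cdot)=0$. At most one circuit passes through $t$, and it gives a single coordinate of modulus $1$. This proves the first claim.

Take distinct points $m,n$ inside edges $e,e'$, and consider a uniform subgraph with odd degree exactly at $m$ and $n$. A circuit $\ell$ can occur in it only if $m$ and $n$ lie in one component of $\Gamma\setminus\ell$. In that case, toggling a path between them in this component shows that $\ell$ has the same probability as in the even subgraph. So $\langle H_e,H_{e'}\rangle$ is the expected number of circuits in this ensemble.

Now take a uniform subgraph with odd degree exactly at $t$ and $u$. Toggle a short segment of the $j$-th edge at $t$ and of the $k$-th edge at $u$, and let $n_{jk}$ be the resulting number of circuits. It suffices to show that $\sum_{j,k}\tau^{j-k}n_{jk}=0$.

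If $t$ or $u$ has degree one, then $n_{jk}$ does not depend on one of its indices. If both have degree three and one path joins them, then $n_{jk}$ is a function of $j$ plus a function of $k$. In these cases the sum vanishes.

If three paths join them, the matching of their edges reverses the cyclic order. Then $n_{jk}$ is a constant plus the indicator of $j+k\equiv l\pmod 3$, for some $l$, and $\sum_j\tau^{2j-l}=0$. ∎

**Lemma 4.3 (Disjoint occurrence along a decision tree).** *Let finitely many sites be coloured independently, each either deterministically or with probability at least $\frac14$ for each colour. Let $\omega',\omega''$ agree on the set $Z$ of random sites queried by a decision tree, and be conditionally independent elsewhere. Fix an event $F$ and a colour $c$.*

*Let $\nu$ be the minimum of $|W'\cap W''\cap Z|$ over certificates $W',W''$ for $F$ in $\omega',\omega''$ whose sites in $Z$ all have colour $c$. Put $\nu=\infty$ if there are none. Then $\mathbb E\,4^{-\nu}\le\mathbb P(F)^2$.*

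This is a weighted variant of Gladkov's extension [5] of the van den Berg–Kesten inequality.

*Proof.* For the empty tree there is equality. So it suffices to show that $\mathbb E\,4^{-\nu}$ does not decrease when a node with two leaf children is turned into a leaf. Let this node query the site $x$. Condition on reaching it, and on all colours in both copies except those at $x$.

Let $q\ge\frac14$ be the probability that $x$ has colour $c$. For the old tree, let $w_1$ be the value of $4^{-\nu}$ when $x$ has colour $c$, and $w_0$ its value otherwise. The old mean is $qw_1+(1-q)w_0$. Certificates realising $w_0$ do not use $x$, so the new value is always at least $w_0$. We may therefore assume $w_1>w_0$, and then the certificates realising $w_1$ use $x$.

If only one of them does, the new value is at least $w_1$ whenever $x$ has colour $c$ in the corresponding copy. This has probability $q$, which suffices.

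If both do, the new value is at least $4w_1$ when $x$ has colour $c$ in both copies. The new mean is then at least $4q^2w_1+(1-q^2)w_0\ge qw_1+(1-q)w_0$. ∎

**Lemma 4.4.** *Let $A$ be an increasing event of finitely many sites, each blue with probability $q$. Suppose that a randomised algorithm decides $A$ and queries every site with probability at most $\delta$. Then*
$$\mathbb P_q(A)\big(1-\mathbb P_q(A)\big)\le\delta\,\frac{d}{dq}\mathbb P_q(A).$$

This is the inequality of R. O'Donnell, M. Saks, O. Schramm and R. Servedio [11], combined with Russo's formula. It is used only to pass from polynomial to exponential decay.
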